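\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Predecessor}{\mathsf{predecessor}}
\newcommand{\Insert}{\mathsf{insert}}
\newcommand{\Delete}{\mathsf{delete}}
\newcommand{\Search}{\mathsf{search}}
\newcommand{\Scan}{\mathsf{scan}}
\newcommand{\Zoom}{\mathsf{zoom}}
\newcommand{\near}{\mathsf{near}}
\newcommand{\far}{\mathsf{far}}

\title{Deterministic Predecessor on the Ultra-Wide Word RAM}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bille, G{\o}rtz, and Stordalen showed that a word RAM extended with ultrawords of $w^{1+\epsilon}$ bits supports predecessor queries in constant time and linear space, with updates in amortized expected constant time. We remove both the randomization and the amortization. Our data structure is deterministic, uses linear space, and performs every operation in worst-case constant time.

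More generally, for ultrawords of $k$ words, $1\le k\le w$, we obtain worst-case time $d^{1+o(1)}$, where $d=\Theta(\log_{2k}w)$, and we show that $d^{1-o(1)}$ is necessary. The case $k=1$ is the ordinary word RAM, where our $(\log w)^{1+o(1)}$ improves the deterministic $O(\log^2w/\log\log w)$ bound of Andersson and Thorup. We also prove that constant time in polynomial space is impossible without multiplication on ultrawords.
\end{abstract}

\section{Introduction}

In the \emph{predecessor problem} we store a set $S$ of $n$ integers of $w$ bits each, subject to three operations.
\begin{itemize}
\item $\Predecessor(x)$: report $\max\{y\in S\mid y\le x\}$, if it exists.
\item $\Insert(x)$: replace $S$ by $S\cup\{x\}$.
\item $\Delete(x)$: replace $S$ by $S\setminus\{x\}$.
\end{itemize}
On the word RAM, van Emde Boas trees with hashing give linear space and $O(\log w)$ expected time~\cite{Boas,Willard}, which is optimal as a function of $w$~\cite{PT06,PT14}. Deterministic solutions are slower. The best known worst-case bound in linear space, again as a function of $w$, is the $O(\log^2w/\log\log w)$ of Andersson and Thorup's exponential search trees~\cite{AT}. This is the best known bound even for membership queries with $w=2\lceil\log n\rceil$, a problem for which Yingchareonthawornchai and Zuzic~\cite{YZ} recently proved that deterministic linear space solutions need $\Omega(\log\log\log n)$ time.

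The \emph{ultra-wide word RAM} (UWRAM) of Farzan et al.~\cite{FLNS} models vector processors. It has long registers, called \emph{ultrawords}, and can access one memory location for each word of an ultraword in a single step. With $w^2$-bit ultrawords, Farzan et al.\ solved the predecessor problem in worst-case constant time and $O(w2^w)$ space. Bille, G{\o}rtz, and Stordalen~\cite{BGS} reduced the space to $O(n)$ and the ultrawords to $w^{1+\epsilon}$ bits. Their solution uses dynamic perfect hashing, so its updates take constant time only in the amortized expected sense. They asked whether constant time with high probability is possible.

\subsection{Our Results}

We show that no randomness is needed, in exactly the model of~\cite{BGS}.

\begin{theorem}\label{thm:constant}
For every fixed $\epsilon>0$, there is a deterministic $O(n)$ space data structure on the UWRAM with $w^{1+\epsilon}$-bit ultrawords that supports $\Predecessor$, $\Insert$, and $\Delete$ in worst-case constant time.
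\end{theorem}

This is one end of a trade-off covering all ultraword lengths. We write \emph{$k$-UWRAM} for the model with ultrawords of $kw$ bits, $1\le k\le w$, and put
\[
d=4+\log_{2k}w .
\]

\begin{theorem}\label{thm:main}
For every $1\le k\le w$, there is a deterministic $O(n)$ space data structure on the $k$-UWRAM that supports $\Predecessor$, $\Insert$, and $\Delete$ in worst-case time
\[
d\cdot 2^{O(\sqrt{\log d\,\log\log d})}=d^{1+o(1)}.
\]
\end{theorem}

For $k=w^\epsilon$ we have $d\le 4+1/\epsilon$, which gives Theorem~\ref{thm:constant}. For $k=1$ we get time $(\log w)^{1+o(1)}$ on the ordinary word RAM, a nearly quadratic improvement over~\cite{AT}. In particular, for $w=O(\log n)$ the bound for deterministic linear space dictionaries drops from $O((\log\log n)^2/\log\log\log n)$ to $(\log\log n)^{1+o(1)}$.

Theorem~\ref{thm:constant} retains two assumptions from~\cite{BGS}: ultrawords have $w^{\Omega(1)}$ components, and they can be multiplied. Both are necessary.

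\begin{theorem}\label{thm:lower}
Suppose that a static predecessor structure on the $k$-UWRAM uses $(nw)^{O(1)}$ space and has a deterministic query algorithm with worst-case time $t=t(w,k)$ for all $n$. Then
\begin{enumerate}
\item[(i)] $t=\Omega(\log w/\log(k\log w))$, and
\item[(ii)] $t=\Omega(\sqrt{\log w})$ if queries use no multiplication on ultrawords, even if $k=w$.
\end{enumerate}
Both bounds allow arbitrary instructions on ordinary words.
\end{theorem}

Part (i) is a short consequence of the cell-probe bounds of P\u{a}tra\c{s}cu and Thorup~\cite{PT06}. It gives $\Omega(d)$ for $k\ge\log w$ and $\Omega(d/\log d)$ for all $k$. Thus Theorem~\ref{thm:main} is optimal up to a factor $d^{o(1)}$, and constant time is possible exactly when $k=w^{\Omega(1)}$. We do not know whether the factor $d^{o(1)}$ can be removed.

\subsection{Techniques}

As in Willard's $y$-fast trie~\cite{Willard} and in~\cite{BGS}, we place dynamic fusion trees~\cite{PT14} below a trie on a sample of the keys. We can then afford $w^{O(1)}$ time and space per trie update. The task is to find the longest prefix of the query that is in the trie.

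The logarithmic method~\cite{BS,Overmars} represents a growing set of $N$ keys by $O(K)$ static dictionaries, with insertion time about $N^{1/K}$; see Hagerup, Miltersen, and Pagh~\cite{HMP}. On the UWRAM we can query all of these at once. The insertions are too slow to index every trie node. They are fast enough for a node with $N$ keys below it to index its descendants with more than $N^{1/K}$ keys, because such descendants appear rarely. One $K$-ary search along the query then divides the logarithm of the number of keys below us by $K$. This is a parallel form of the weight reduction in exponential search trees~\cite{Andersson,AT}. With $K\approx\sqrt k$ it gives $O(d)$ searches of $O(d)$ steps, which suffices for Theorem~\ref{thm:constant}. Berger et al.~\cite{BHPPRT} used parallel access to derandomize dictionaries by means of expanders; we need no expanders.

To get from $d^2$ to $d^{1+o(1)}$ we let tries and dictionaries call each other. A dictionary that is allowed slow insertions can encode its keys as short strings and store them in a trie with a much shorter search. The closest idea we know is Pagh's dynamic universe reduction~\cite{Pagh}. A trie can in turn use such dictionaries to skip many weight reductions at once. These lookups are too expensive for every step of a search, so we make them only occasionally and backtrack when one of them succeeds, in the spirit of searching with unreliable answers~\cite{FRPU}. Each backtrack is paid for by a proportional number of weight reductions.

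\subsection{Outline}

Section~\ref{sec:model} contains the model and some tools. Section~\ref{sec:flat} gives deterministic parallel dictionaries. Section~\ref{sec:coded} builds dictionaries from tries, and Section~\ref{sec:trie} builds tries from dictionaries. Section~\ref{sec:linear} completes the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{The Ultra-Wide Word RAM Model}\label{sec:model}

We start from a word RAM with $w$-bit words and the usual instructions, including multiplication. Space is the length of the prefix of memory that is accessed. As usual, we assume that $O(n)$ words can be addressed by one word, that $w$ exceeds a sufficiently large constant, and that the word constants used by fusion trees are available. Logarithms are binary. We use the following result of P\u{a}tra\c{s}cu and Thorup~\cite{PT14}: a \emph{dynamic fusion tree} maintains $w^{O(1)}$ keys with satellite pointers, deterministically and in linear space, with constant time per insertion, deletion, predecessor query, and successor query.

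\subsection{Instructions and Parallel Programs}

The $k$-UWRAM adds ultrawords consisting of $k$ words, called \emph{components}. It supports addition, subtraction, shifts, and bitwise boolean operations on ultrawords, and an operation $\mathsf{compress}$ that collects the lowest bit of each component in one word. It can read or write $k$ contiguous words, and it can perform \emph{scattered} reads and writes at the $k$ addresses held in an ultraword. Following~\cite{BGS}, it also has componentwise multiplication. Throughout, let
\[
K=\max\{2,\lfloor\sqrt k\rfloor\},\qquad h_0=\min\{h\mid K^h>w\}.
\]
Then $K^2=O(k)$, $K^{h_0}\le w^2$, and $h_0=\Theta(d)$.

A \emph{short program} is a straight-line program of constant length on words. It may use addition, subtraction, boolean operations, comparisons, selection between two values, either half of a $2w$-bit product, and memory reads. Each of these has a constant time componentwise version~\cite[Section~2]{BGS}. Hence we can run $O(K^2)$ instances of a short program in constant time. The instances obtain their indices from a table of $O(k)$ words. With $\mathsf{compress}$ and a most significant bit computation~\cite{FW}, we also find the last instance that reports success.

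A short program can compute $x\bmod M$ for $1\le M<2^w$, given $R=\lfloor(2^w-1)/M\rfloor$. Indeed, $2^w/M-1\le R\le2^w/M$, so the high half of $xR$ is $\lfloor x/M\rfloor$ or $\lfloor x/M\rfloor-1$, and one conditional subtraction corrects the remainder.

\subsection{Background Work}

A data structure has \emph{cost} $U$ if its creation and each update take at most $U$ ordinary word instructions, and it has allocated at most $(t+1)U$ words by the end of its $t$th update. In Sections~\ref{sec:flat}--\ref{sec:trie} we allocate memory by advancing one global pointer, and we never free it. Dictionaries in those sections are insert-only and store one word with each key. A balanced search tree next to each dictionary lets updates look up keys in $O(w)$ time.

To update a structure \emph{in the background}, we keep a visible and a hidden copy. We update the hidden copy, exchange the roles, and update the other copy. This job takes $O(U)$ instructions and can be suspended at any point, while queries use the visible copy. We schedule jobs by the largest-first rule of Levcopoulos and Overmars~\cite{LO} and Dietz and Sleator~\cite{DS}.

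\begin{lemma}\label{lem:counters}
Consider fewer than $2^w$ counters, each created with value $0$. In every round the counters are increased by at most $A$ in total, and then a largest counter, and possibly others, are removed. No counter ever exceeds $(w+1)A$.
\end{lemma}

To see this, let $\Phi=\sum_i2^{x_i/A}$, summing over the values $x_i$ of all counters not yet removed, including those not yet created. Suppose that increments $\delta_i$ result in maximum value $y$. They increase $\Phi$ by at most $2^{y/A}\sum_i(1-2^{-\delta_i/A})\le2^{y/A}$, and the removal decreases it by at least $2^{y/A}$. So $\Phi<2^w$ between rounds. All counters are then below $wA$, and a round adds at most $A$.

\section{Deterministic Parallel Dictionaries}\label{sec:flat}

\subsection{Static Dictionaries}

Deterministic static dictionaries with near-linear construction time are known~\cite{HMP}. We need lookups to be short programs, so we give a direct construction. It derandomizes multiply-shift hashing~\cite{DHKP} by conditional expectations, as done by Raman~\cite{Raman}, and evaluates the expectations by sorting.

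Consider $m$ one-word keys and $1\le c<w$. For odd $a$, the hash value of $x$ is the top $c$ bits of $ax\bmod2^w$. Call an ordered pair $(x,y)$ of distinct keys \emph{bad} if $a(x-y)\bmod2^w<2^{w-c}$. If two keys collide, then one of their two orderings is bad. Let $2^s$ be the largest power of two dividing $x-y$. For uniformly random odd $a$, the word $a(x-y)\bmod2^w$ is uniform among the odd multiples of $2^s$. So the pair is bad with probability at most $2^{-c}$.

Now condition on $a\equiv a_0\pmod{2^t}$, where $t\ge1$, and put $r=\min\{w,s+t\}$. The word $a(x-y)\bmod2^w$ is uniform among the words congruent to $a_0(x-y)$ modulo $2^r$. If $r\le w-c$, the pair is bad with probability $2^{-c}$. Otherwise the probability is $2^{r-w}$ when
\[
(a_0x-a_0y)\bmod2^r<2^{w-c},
\]
and $0$ when not. For each $s$, we group the keys by their lowest $s$ bits, divide each group according to the next bit, and sort both parts by $a_0x\bmod2^r$. For a given $x$, the keys $y$ of the opposite part that satisfy the inequality form a cyclic interval, which we find by binary search. Thus we can compute the conditional expected number of bad pairs exactly in $mw^{O(1)}$ time. Fixing the bits of $a$ from the lowest, we find a multiplier with at most $m(m-1)/2^c$ colliding pairs.

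We use these multipliers in the two-level scheme of Fredman, Koml\'os, and Szemer\'edi~\cite{FKS}. At the first level we take $m\le2^c\le2m$, so the bucket sizes satisfy $\sum_im_i^2\le3m$. For a nonempty bucket we take $m_i^2\le2^c\le2m_i^2$ and get no collisions. The top $c$ bits of a word are the high half of its product with $2^c$, so a lookup is a short program. For keys of three words, we let the value of the first word point to a dictionary for the second word, and so on. A failed lookup continues in a fixed empty dictionary. We have shown the following.

\begin{lemma}\label{lem:static}
A static dictionary on $m$ keys of at most three words can be built deterministically in $(m+1)w^{O(1)}$ time and space, such that lookups are done by one fixed short program.
\end{lemma}

\subsection{Batches}\label{sec:batches}

A \emph{parameter} is a power of two $u\ge w^4$. We use the following version of the logarithmic method for at most $u^\lambda$ insertions, where $\lambda\le w^2$. Number the insertions from $0$. For $1\le i\le\lambda$ and $\tau\ge0$, \emph{batch} $(i,\tau)$ consists of the keys whose numbers lie in
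\[
\bigl[(\tau-1)u^i-2u^{i+1},\ (\tau-1)u^i\bigr).
\]
Its \emph{level} is $i$, and for $i<\lambda$ its \emph{parent} is $(i+1,\lfloor\tau/u\rfloor)$. After $t$ insertions, the batches $(i,\lfloor t/u^i\rfloor)$ are \emph{current}.

Each batch is processed once. The empty batches $(i,0)$ are processed at creation, from level $\lambda$ down. For $\tau\ge1$, the work on $(i,\tau)$ is spread evenly over the $u^i/2$ insertions starting with number $(\tau-1)u^i$. In addition, after every insertion we build a static dictionary on the last $2u$ keys. The schedule has three properties.
\begin{enumerate}
\item[(B1)] The current batches are finished, form a chain under the parent relation, and contain all keys except possibly the last $2u$. Indeed, the one at level $i$ covers the numbers from $t-2u^{i+1}$ to $t-2u^i$.
\item[(B2)] A batch is finished before any child is started. For $\tau\ge1$, a child of $(i,\tau)$ starts at number $\tau u^i-u^{i-1}\ge(\tau-\frac12)u^i$ or later.
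\item[(B3)] If a batch of $m$ keys is processed in $(m+1)V$ time and space, then the cost is $uVw^{O(1)}$. For the time, a batch has $O(u)$ keys per insertion available to it. For the space, at most $t/u^i$ nonempty batches of level $i$ have started after $t$ insertions, and they hold at most $2ut$ keys in total.
\end{enumerate}
Taking $\lambda=2K$ and processing each batch by Lemma~\ref{lem:static} gives our first dynamic dictionary.

\begin{lemma}\label{lem:flat}
For every parameter $u$, up to $u^{2K}$ three-word keys can be maintained at cost $uw^{O(1)}$ as the union of $2K+1$ static dictionaries. In particular, $K$ lookups amount to $O(K^2)$ instances of a short program.
\end{lemma}

\section{From Tries to Dictionaries}\label{sec:coded}

A \emph{trie of order $h\le h_0$ with parameter $u$} stores at most $u^{K^h}$ strings of length less than $K^h$ over the alphabet $\{0,\ldots,u-1\}$. It has one node for each prefix of a stored string, and always a root. All strings come from a prefix-closed family whose members have distinct \emph{labels} of three words. There are two operations.
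\begin{itemize}
\item $\Insert(\sigma)$: add $\sigma$, which is given with the labels of all its prefixes.
\item $\Search(\sigma)$: return the node of the longest prefix of $\sigma$ in the trie. Here $\sigma$ is given by its length and by a short program that maps $p$ to the $p$th character and to the label of the prefix of length $p$.
\end{itemize}
Suppose that, for every parameter $u$, we have a trie of order $2h+2$ with cost $uw^{c_0}$ and search time $T$, where $c_0$ is a constant. We build a dictionary for $u^\lambda$ keys, where $\lambda=K^h$. We use the batches of Section~\ref{sec:batches} and a single trie with parameter $u^3$. At first the keys are single words.

\subsection{Insertions}

We process a batch $(i,\tau)$ as follows.

\paragraph*{Step 1: Choose primes that separate the batch.}
We choose $2\lambda$ primes $q_1,\ldots,q_{2\lambda}$, with repetitions allowed, from the first $uw$ primes. These are all at most $(uw)^2<u^3$. Call a pair of keys in the batch \emph{unseparated} if they agree modulo all primes chosen so far. Their difference has fewer than $w$ prime divisors. By averaging, some candidate therefore reduces the number of unseparated pairs by a factor of at least $u$. We find it by trying all candidates and counting pairs by sorting. There are fewer than $u^{2\lambda}$ pairs initially, so none remain at the end.

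\paragraph*{Step 2: Insert the codes.}
For any word $x$, its \emph{code} for the batch is its code for the parent batch, followed by the characters
\[
\tau\bmod u,\quad x\bmod q_1,\quad\ldots,\quad x\bmod q_{2\lambda}.
\]
At level $\lambda$ the code consists of these characters alone. Codes have length at most $\lambda(2\lambda+1)<K^{2h+2}$, and the keys in the batch have distinct codes. We insert their codes in the trie and mark the last node of each with the key and its value. Each trie insertion is completed within one dictionary insertion. There are at most $2\lambda u^{\lambda+1}$ trie insertions in total, which is within the capacity.

To define the labels, consider a nonempty prefix of length $p$ of a code of $x$. Let $(i',\tau')$ be the batch that contributed its last character, and let $M$ be the least common multiple of the primes used in the prefix. Its label is $(p,\tau',x\bmod M)$, and the empty string has label $(0,0,0)$. The length $p$ determines $i'$. The characters of the form $\tau\bmod u$ are the base-$u$ digits of $\tau'$, since $\tau\le1$ at level $\lambda$. The batch determines all the primes. So, by the Chinese remainder theorem, the prefix and its label determine each other.

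\paragraph*{Step 3: Collect the marks.}
Whenever a trie insertion creates a node $z$, we give $z$ a static dictionary of the at most $\lambda$ marks on the path from the root to $z$, inclusive. These marks never change afterwards. By (B2), all marks on proper ancestors of $z$ come from finished batches. If $z$ itself is ever marked, then it is marked by the insertion that creates it, because codes in one batch are distinct and equally long, and descendant batches start later.

\medskip
A batch of $m$ keys takes $(m+1)u^{O(1)}$ time and space. By (B3) the cost is $u^{O(1)}$, with an exponent depending only on $c_0$.

\subsection{Lookups}

After every insertion we write a table for the current batch of level $1$. For each position of its codes, the table holds $\tau'$, $M$, and the digit or prime at that position, along with the reciprocals from Section~\ref{sec:model}. If $M\ge2^w$, it records instead that $x\bmod M=x$. Using this table, a short program computes any character or label of the code of a query $x$.

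We search for this code in the trie. We then look up $x$ in the static dictionary of the returned node and in that of the last $2u$ keys. If $x$ belongs to a current batch, its code for that batch is a prefix of the search string, so its mark is found. By (B1) the lookup is correct.

For three-word keys we nest dictionaries as in Lemma~\ref{lem:static}. A lookup makes at most three one-word lookups. An insertion creates at most two dictionaries and inserts into at most three. This proves the following.

\begin{lemma}\label{lem:coded}
For every constant $c_0$ there is an integer $c_1$ with the following property. Suppose that, for every parameter $u$, there is a trie of order $2h+2\le h_0$ with cost $uw^{c_0}$ and search time $T$. Then, for every parameter $u$, there is a dictionary for $u^{K^h}$ three-word keys with cost $u^{c_1}$ and lookup time $O(T)$.
\end{lemma}

We call this a \emph{dictionary of order $h$}.

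\section{The Weighted Trie}\label{sec:trie}

We construct tries of all orders $h\le h_0$ by induction on $h$. The construction uses an absolute constant $g$, fixed in Section~\ref{sec:insert}. Put
\[
C=g+3,\qquad \mu=2^{\lceil\sqrt{\log d\,\log\log d}\,\rceil}.
\]
Call $h$ \emph{small} if $h<2C\mu$. If $h$ is not small, let $F\ge1$ be the largest integer with $C2^F\le h/\mu$.

\subsection{Data Structure}

The \emph{weight} of a node is the number of inserted strings that have it as a prefix. Let $W_j=u^{K^j}$. The \emph{class} of a node is the least $j\ge0$ such that its weight is at most $W_j$. Classes lie in $\{0,\ldots,h\}$ and do not increase along a downward path.

A node $v$ stores its label, depth, weight, and class, and an array of $u$ child pointers. It also has the following dictionaries, which map labels of proper descendants to their nodes.
\begin{itemize}
\item For $0\le j\le h$, a dictionary $\near(v,j)$ from Lemma~\ref{lem:flat} with parameter $W_{\max\{j-1,0\}}$. Its \emph{threshold} is $j$.
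\item If $h$ is not small, then for $g\le j'\le j\le h$ with $j-j'<2^F$, a dictionary $\far(v,j,j')$ from Lemma~\ref{lem:coded} of order $j-j'+g+1$ with parameter $W_{j'-g}$. Its \emph{threshold} is $j'$.
\end{itemize}
If $j-j'<2^f$ and $1\le f\le F$, then the tries inside $\far(v,j,j')$ have order at most
\begin{equation}\label{eq:order}
2(2^f+g)+2\ \le\ C2^f\ \le\ h/\mu,
\end{equation}
so the induction is well founded.

The dictionaries with first index $j$ are abandoned when the class of $v$ exceeds $j$. Until then $v$ has at most $w^2W_j\le W_j^2$ proper descendants. This is within their capacities, which are at least $W_j^2$ and $W_{j+1}$, respectively. We maintain the following invariant.
\begin{quote}
Every dictionary of $v$ that is not abandoned contains all proper descendants of $v$ whose class is at least its threshold.
\end{quote}
It may contain other descendants too. A dictionary with positive threshold is created only when it receives its first key, and counts as empty before that.

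\subsection{Insertions}\label{sec:insert}

We follow the child pointers, create the missing nodes, and update the weights and classes. We insert every new node immediately into $\near(v,0)$ for each proper ancestor $v$ of class $0$. The path has at most $w^2$ nodes, so this contributes $uw^{O(1)}$ to the cost.

Now consider a dictionary of $v$ with threshold $j'\ge1$. Let $L=\lfloor W_{j'-1}/w^4\rfloor\ge1$, and divide the insertions passing through $v$ into rounds of $L$. At the end of each round we select a heaviest proper descendant not previously selected, if there is one. We insert it in the background during the next round. The unselected descendants are kept in a balanced search tree ordered by weight, at $w^{O(1)}$ time per insertion.

One round adds at most $w^2L$ to the weights of the descendants. By Lemma~\ref{lem:counters}, a descendant that is not yet visible in the dictionary has weight at most
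\[
(w+1)w^2L+L\le w^4L\le W_{j'-1}.
\]
Its class is therefore below $j'$, which proves the invariant.

A near dictionary with threshold $j'$ has cost $W_{j'-1}w^{O(1)}=Lw^{O(1)}$, so its job needs $w^{O(1)}$ instructions per insertion through $v$. A far dictionary has cost $W_{j'-g}^{c_1}$. If $2^{g-1}\ge c_1+1$, then
\[
W_{j'-1}=W_{j'-g}^{K^{g-1}}\ge w^4\,W_{j'-g}^{c_1},
\]
so this cost is at most $L$. The job then needs only $O(1)$ instructions per insertion, including all work in the structures nested inside it.

Every job is preceded by a complete round, to which we charge the memory it allocates. Hence the same bounds hold for space. In particular, a dictionary whose parameter is too large for a word is never created.

An insertion serves $O(w^2h^2)$ dictionaries. The trie thus has cost $uw^{c_0}$ for an absolute constant $c_0$. Each far dictionary contributes only $O(1)$ instructions of its job, so $c_0$ does not depend on $c_1$, on $g$, or on the depth of the induction. We may therefore fix $c_0$ first, then $c_1$ by Lemma~\ref{lem:coded}, and finally $g$.

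\subsection{Plain Search}

Fix a search string. Let $\kappa(q)$ be the class of its prefix of length $q$. Put $\kappa(q)=-\infty$ if that prefix is not in the trie or $q$ exceeds the length of the string. The function $\kappa$ is nonincreasing. The search keeps a node $v$ on the search path, starting at the root. We denote its depth by $p$ and its class by $j=\kappa(p)$. The node moves only downwards, by three kinds of steps.
\begin{itemize}
\item A \emph{child step} moves to depth $p+1$ using the child array. If there is no such child, the search ends and returns $v$.
\item A \emph{near step with stride $\Delta$} moves to the largest depth among $p,p+\Delta,\ldots,p+K\Delta$ that has class $j$. We look up the $K$ labels in $\near(v,j)$ and let each instance check the class of the node it finds. This takes constant time.
\item A \emph{far step to $q>p$ with threshold $j'$} moves to depth $q$ if $\kappa(q)\ge j'$, and otherwise stays. We look up one label in $\far(v,j,j')$ and check the class.
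\end{itemize}
The last two steps are correct by the invariant.

For $1\le b\le e$, let $\Scan(e,b)$ perform near steps with strides $K^{e-1},K^{e-2},\ldots,K^{e-b}$. A near step that advances less than $K\Delta$ leaves $\kappa(p+\Delta)<\kappa(p)$. The next step then also advances less than its maximum. Hence $\Scan(e,b)$ either increases $p$ by at least $K^e$, or ends with
\begin{equation}\label{eq:scan}
\kappa(p+K^{e-b})\le\kappa(p)-1 .
\end{equation}

The \emph{plain search} alternates between $\Scan(h,h)$ and a child step. Strings are shorter than $K^h$, so each scan ends with $\kappa(p+1)<\kappa(p)$. Starting in class $j$, the plain search therefore takes $O((j+1)h)$ time. We use it when $h$ is small, and it then takes $O(\mu h)$ time. For Theorem~\ref{thm:constant} alone, the plain search suffices and no far dictionaries are needed.

\subsection{Search with Backtracking}

Suppose that $h$ is not small, and let $b=\lceil h/2^F\rceil=O(\mu)$. Far steps cannot see classes below $g$. We therefore define $\hat\kappa(q)=\kappa(q)$ if $\kappa(q)\ge g$, and $\hat\kappa(q)=-\infty$ otherwise. This function is also nonincreasing.

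For $0\le f\le F$ and $e\ge b2^f$ we give a procedure $\Zoom(f,e)$. It is called with $\kappa(p)\ge g$ and preserves this condition. We say that a call \emph{overshoots} if it increases $p$ by at least $K^e$. We will show that a call that does not overshoot ends with
\begin{equation}\label{eq:zoom}
\hat\kappa\bigl(p+K^{e-b2^f}\bigr)\le\kappa(p)-2^f .
\end{equation}
Let $\Zoom(0,e)$ be $\Scan(e,b)$, for which~\eqref{eq:zoom} follows from~\eqref{eq:scan}. For $f\ge1$, put $e_1=e-b2^{f-1}$ and $e_2=e-b2^f$, and proceed as follows.

\paragraph*{Step 1: Zoom on the long strides.}
Call $\Zoom(f-1,e)$. If it overshoots, return.

\paragraph*{Step 2: Zoom on the short strides.}
Call $\Zoom(f-1,e_1)$. If it overshoots, restart from step~1.

\paragraph*{Step 3: Check the result.}
Make a far step to $p+K^{e_2}$ with threshold $\max\{g,\kappa(p)-2^f+1\}$. If it moves, restart from step~1. Otherwise return.

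\medskip
A call that returns in step~1 overshoots. A call that returns in step~3 satisfies~\eqref{eq:zoom}, since its far step did not move.

We claim that the class drops by at least $2^{f-1}$ in every pass through the steps that ends in a restart. By induction, at the start of step~2 we have $\hat\kappa(p+K^{e_1})\le\kappa(p)-2^{f-1}$. If step~2 overshoots, it reaches or passes the depth $p+K^{e_1}$. Since $\hat\kappa$ and $\kappa$ agree at the current node, the class drops as claimed. Similarly, at the start of step~3 we have $\hat\kappa(p+K^{e_2})\le\kappa(p)-2^{f-1}$, and a successful far step moves to exactly this depth.

Passes with the same $f$ are disjoint in time, and the class never increases. So there are at most $h/2^{f-1}$ restarts at level $f$ during an entire search. In particular, all calls terminate.

The full search is as follows. While $\kappa(p)\ge g$, we call $\Zoom(F,b2^F)$ and then make a child step. Once the class is below $g$, we finish by a plain search in $O(h)$ time. The answer is correct, because $v$ always lies on the search path and is returned only when the next child is missing.

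\paragraph*{Running time.}
Let $N_f$ be the number of calls and $P_f$ the number of passes at level $f$. Since $h\le b2^F\le2h$, all depths fit in a word and the outermost calls cannot overshoot. They end with $\hat\kappa(p+1)\le\kappa(p)-2^F$. The class thus drops by at least $2^F$ between consecutive outermost calls, and $N_F\le h/2^F+1\le2h/2^F$. For $f\ge1$ we have $N_{f-1}\le2P_f$ and $P_f\le N_f+h/2^{f-1}$, that is,
\[
2^{f-1}N_{f-1}\le2^fP_f\le2^fN_f+2h .
\]
It follows that $2^fN_f$ and $2^fP_f$ are at most $2h(F+1)$ at every level.

Let $T(h)$ be the worst-case search time for order $h$, over all parameters. Let $\phi(y)$ be the maximum of $T(h)/h$ over $1\le h\le y$, with $\phi(y)=0$ for $y<1$. By~\eqref{eq:order} and Lemma~\ref{lem:coded}, a far step at level $f$ takes $O(2^f\phi(h/\mu))$ time. Therefore
\[
T(h)=O\Bigl(h+bN_0+\sum_{f=1}^FP_f\,2^f\phi(h/\mu)\Bigr)=O\bigl(hF\mu+hF^2\phi(h/\mu)\bigr).
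\]
Together with the bound for small orders, this gives $\phi(y)\le\Gamma\max\{\mu,\phi(y/\mu)\}$ for all $y\le h_0$, where $\Gamma=O(\log^2d)$. Unrolling the recurrence,
\[
\phi(h_0)\le\mu\,\Gamma^{1+\log h_0/\log\mu}=2^{O(\sqrt{\log d\,\log\log d})}.
\]

\subsection{Predecessor Queries and Deletions}

We store the binary representations of the keys in a trie of order $h_0$ with the smallest parameter $u=\Theta(w^4)$. Its capacity exceeds $2^w$. The label of a prefix consists of its length and its bits padded with zeros, which a short program computes from a table of masks. This table and the index table of Section~\ref{sec:model} are built at creation.

Deleted keys remain in the trie, and the leaves of the other keys are \emph{live}. We keep the live leaves in a sorted doubly linked list. Every node stores an array of its ancestors, including itself, and pointers to its smallest and largest live leaf. An update changes these pointers only along one path, and the list position of a new key can be read off from them. The cost remains $w^{O(1)}$.

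For $\Predecessor(x)$, we first search for $x$. A $K$-ary search in the ancestor array of the returned node finds the deepest ancestor $z$ with a live leaf, in $O(h_0)$ time. If there is none, the set is empty. If $z$ is a leaf, the answer is $x$. Otherwise all live leaves of $z$ are below the child that $x$ does not enter, so they are all smaller or all larger than $x$. The answer is then the largest of them, or the list element before the smallest of them. We have proved the following.

\begin{lemma}\label{lem:slow}
There is a deterministic dynamic predecessor structure with satellite pointers that has cost $w^{O(1)}$ and worst-case query time $T=d\cdot2^{O(\sqrt{\log d\,\log\log d})}$.
\end{lemma}

\section{Reducing to Linear Space and Fast Updates}\label{sec:linear}

Let $L=w^{O(1)}$ be at least $w$ and at least the cost in Lemma~\ref{lem:slow}, and let $Z=(w+1)L$. We detect updates that do not change $S$ by a query and ignore them. We divide the other updates into \emph{phases} of $L$.

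\paragraph*{Step 1: Divide the keys into chunks.}
We partition $S$ into a doubly linked list of nonempty \emph{chunks} of at most $L$ consecutive keys. Each is a dynamic fusion tree in a block of $O(L)$ words, and blocks are recycled through a free list. A chunk with $L$ keys is \emph{full}. We ensure that at least one of any two adjacent chunks is full.

A new key enters the chunk of its predecessor, or the first chunk if it has none. If the chunk overflows, its largest key moves to the next chunk if that exists and is not full, and otherwise to a new chunk. When we delete from a full chunk that has a non-full neighbor, we refill it with the nearest key of that neighbor. Empty chunks are discarded.

These rules preserve the condition, and they change the set of chunk minima by $O(1)$ elements per update. An interval containing $m$ keys contains $O(m/L+1)$ chunk minima, and at least one if $m>L$.

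\paragraph*{Step 2: Divide the universe into ranges.}
We partition the universe into a list of intervals called \emph{ranges}, initially one. Their left endpoints are stored in the structure of Lemma~\ref{lem:slow}. Each range keeps the chunk minima inside it in a fusion tree, and counts the updates to $S$ that have fallen in it since its creation. We keep the counters in a sorted list of groups of equal value. An increment, creation, removal, or search for the maximum then takes constant time.

After each phase we take a range with the largest counter and a neighbor of it, if there is one, and replace them by new ranges. To form these, we scan the chunks in their union and cut at a chunk minimum whenever at least $2Z$ keys have accumulated. A final piece with fewer than $2Z$ keys joins the previous piece, if there is one.

By Lemma~\ref{lem:counters}, no counter exceeds $Z$. Inductively, a new range has between $2Z$ and $5Z$ keys, and so it has between $Z$ and $6Z$ keys during its life. The lower bounds are waived for a range that is the whole universe. The induction goes through because the union of two ranges has at least $2Z$ keys, and the pieces have fewer than $2Z+L\le3Z$ keys before the final one is joined.

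Thus every range holds $O(w)$ chunk minima, and at least one unless $S$ is empty. A replacement creates at most six ranges. It takes $O(L)$ time and allocates $O(L)$ words, including the $O(1)$ updates to the structure of Lemma~\ref{lem:slow}.

To locate $x$, we find its range in $O(T)$ time and then its predecessor or successor among the minima of that range. This gives the chunk containing the predecessor of $x$ or the chunk after it; if $x$ has no predecessor, it gives the first chunk. Changed chunk minima are located in the same way. So a query takes $O(T)$ time and a whole phase takes $O(LT)$ time, both in the worst case. After $t$ updates the space is $O(t+L)$.

\paragraph*{Step 3: Spread out the phases.}
We keep two copies of this structure and use them for queries in alternate phases, numbered from $0$. During phase $i\ge1$, the idle copy performs the updates of phases $i-2$ and $i-1$, spending $O(T)$ time per update. In phase $i+1$ it therefore represents the set $S_0$ that was stored at the start of phase $i$. In phases $0$ and $1$ we take $S_0=\emptyset$ and consult no copy.

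From the start of every phase, and for two phases, we maintain two further fusion trees. The set $X$ holds the keys deleted since that moment. The set $R\subseteq S$ starts empty. An insertion adds its key to $R$. A deletion removes its key from $R$ and adds the next smaller key of $S$, if any, to $R$.

A query uses the pair $(X,R)$ that was started when the set was $S_0$. It returns the larger of the predecessors of $x$ in $R$ and in $S_0$, ignoring the latter if it is in $X$. Both candidates belong to $S$. Suppose that the true answer $y$ is not in $R$. Then $y$ has been present throughout, and no deletion has removed the key immediately following $y$. So the key following $y$, taken to be $\infty$ if there is none, has never increased. It now exceeds $x$, and hence it did so in $S_0$. Thus $y$ is the predecessor of $x$ in $S_0$ and $y\notin X$, so the query is correct.

All operations now take $O(T)$ time in the worst case. We place the two copies and the $O(1)$ additional fusion trees in interleaved parts of memory. No copy is created during the first $L$ updates, so the space after $t$ updates is $O(t+1)$.

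\paragraph*{Step 4: Rebuild globally.}
Finally we apply global rebuilding~\cite{Overmars} continuously. In a second, interleaved part of memory we build a fresh instance by copying the keys in decreasing order, eight per update. Updates in the part of the universe already copied go to both instances. When the copy is complete, it replaces the old instance and the next rebuild begins in the freed memory.

A rebuild that starts with $n_0$ keys ends within $n_0/7+O(1)$ updates. The new instance lives for two rebuilds. In that time it receives $O(n_0+1)$ updates, and $n\ge n_0/2-O(1)$. The space is therefore linear at all times. This completes the proof of Theorem~\ref{thm:main}, and hence of Theorem~\ref{thm:constant}.

\section{Lower Bounds}\label{sec:lower}

Write $\lg x=\lceil\log(x+2)\rceil$. P\u{a}tra\c{s}cu and Thorup~\cite{PT06} proved the following. If $n$ keys of $w$ bits are stored in $s\ge n$ cells of $B\ge w$ bits, and $a=\lg(s/n)+\lg B$, then the worst-case number of cell probes of a deterministic predecessor query is
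\begin{equation}\label{eq:pt}
\Omega\left(\min\left\{\log_Bn,\ \ \lg\frac{w-\lg n}{a},\ \
\frac{\lg\frac wa}{\lg\bigl(\frac{a}{\lg n}\lg\frac wa\bigr)},\ \
\frac{\lg\frac wa}{\lg\bigl(\lg\frac wa\big/\lg\frac{\lg n}{a}\bigr)}\right\}\right).
\end{equation}
We use the communication view of queries~\cite{Miltersen}. Alice holds $x$ and runs the query, while Bob holds the memory as it was before the query. Any constants or initial register contents count as part of that memory. For each instruction, Alice sends $\alpha$ bits, and Bob returns $B$ bits that depend only on this message and his memory. Tabulating his replies gives a cell-probe structure with $2^\alpha$ cells and $t$ probes. We may pad both messages and replies. Let $\ell=O(\log(nw))$ be the number of bits in an address.

\subsection{Short Ultrawords}

Part (i) of Theorem~\ref{thm:lower} is trivial for $k>\sqrt w$. Otherwise, take $\log n=\lceil\log^2w\rceil$. Alice sends $k$ addresses and Bob returns their contents, so we can take $B=kw$ and $a=\Theta(k\log^2w)$. The first two terms of~\eqref{eq:pt} are $\Theta(\log w)$, the third is $\Theta(\log w/\log(k\log w))$, and the fourth is $\Theta(\log w/\log\log w)$. This proves (i).

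\subsection{Ultrawords without Multiplication}

For part (ii), we show that a short message confines all addresses of a scattered read to a small set known to Bob. The \emph{window} of a word at offset $o$ is the string of its bits at positions $o,\ldots,o+\ell-1$, taken modulo $w$. An address equals its own window at offset $0$.

Suppose that Alice is about to execute instruction $i$. For $0\le j<i$, let $E_j$ be the set of signed subset sums, modulo $w$, of the ultraword shift amounts in instructions $j+1,\ldots,i-1$. These sets decrease with $j$, contain $0$, and have size at most $3^t$. Alice sends
\begin{itemize}
\item instructions $1,\ldots,i$, with their shift amounts and the addresses of all single-word and contiguous reads, and
\item the windows, at all offsets in $E_0$, of $x$ and of every single-word result so far.
\end{itemize}
This takes $O(t3^t\ell+t\log w)$ bits.

Call a word \emph{active} if it is held in a register, possibly as a component, or in a cell written by the query. Bob computes sets $V_0\subseteq\cdots\subseteq V_{i-1}$ such that $V_j$ contains the windows, at all offsets in $E_j$, of all words active after instruction $j$. He starts with the zero string and the windows of $x$. He obtains $V_j$ from $V_{j-1}$ according to instruction $j$.
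\begin{itemize}
\item For a single-word result, including that of $\mathsf{compress}$, the windows are in the message. A write only copies active words.
\item For a boolean operation, addition, or subtraction on ultrawords, a window of the result is determined by its offset, the windows of the operands at that offset, and at most two carries. The second carry is needed if the window wraps around. Bob adds all possible outcomes.
\item For a shift by $r$, a component of the result is assembled from two adjacent components of the operand, or from zeros. Its window at offset $o\in E_j$ is determined by $o$, $r$, and their windows at offset $o\pm r\in E_{j-1}$. Bob again adds all possible outcomes.
\item For an ultraword read, each component is an active word or the original content of a cell. The address of that cell is in $V_{j-1}$ if the read is scattered, and is one of $k$ known addresses if it is contiguous. Bob adds all windows of all these cells.
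\end{itemize}
There are only $w$ offsets, so $|V_j|\le w^{O(1)}|V_{j-1}|^2$ in every case. Hence $|V_{i-1}|\le w^{O(2^t)}$. Bob returns the addresses and original contents of the cells in $V_{i-1}$ and of the cells that instruction $i$ names explicitly. Alice knows her own writes, so she can now execute the instruction.

Let $q=\lceil\sqrt{\log w}\rceil$ and $\log n=2^q$. If $t>q/4$, we are done. Otherwise, for large $w$, the messages have at most $2^{2q}$ bits and we can take $\log B=O(2^{q/4}\log w)\le2^{q/2}$. After padding, $a=\Theta(2^{2q})$. The four terms of~\eqref{eq:pt} are then $\Omega(2^{q/2})$, $\Theta(\log w)$, $\Theta(\log w/q)$, and $\Theta(\log w/\log\log w)$. Thus $t=\Omega(\sqrt{\log w})$, which completes the proof of Theorem~\ref{thm:lower}.

\section{Conclusion and Open Problems}

With $w^{1+\epsilon}$-bit ultrawords, the predecessor problem has a deterministic linear space solution with worst-case constant time operations. Neither the ultraword length nor the multiplication can be dispensed with. For every $k$, the deterministic complexity in linear space is $d^{1\pm o(1)}$.

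The main remaining question is whether $O(d)$ can be achieved. For $k=1$, this asks for a deterministic linear space structure with the exact van Emde Boas bound. Our search loses a factor $O(\log^2d)$ in each round of the recursion between tries and dictionaries. Even a constant loss per round would leave a factor $2^{O(\sqrt{\log d})}$ in our recurrence, so a further idea seems to be needed.

\end{document}
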